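\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title[Gevrey regularity of CR-diffeomorphisms]{Gevrey regularity of Cauchy--Riemann diffeomorphisms and Bernstein--Sato theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the reflection principle for real-analytic CR-manifolds survives at nonminimal points, once analyticity is replaced by Gevrey regularity. If a connected real-analytic CR-manifold, of any CR-dimension and codimension, is holomorphically nondegenerate and minimal at one point, then its $C^\infty$ CR-diffeomorphisms onto real-analytic CR-manifolds are Gevrey at every point. For hypersurfaces of infinite type, this property characterizes holomorphic nondegeneracy. The proof rests on the theory of Bernstein--Sato polynomials, and applies to all real-analytic first order structures which are generically of finite type.
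\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Poincar\'e's 1907 paper \cite{Po} opened the problem of deciding when two real submanifolds of complex space are locally the same. Real-analytic submanifolds can be compared by three kinds of maps: biholomorphisms, formal power series, and smooth solutions of the tangential Cauchy--Riemann equations. For Levi-nondegenerate hypersurfaces the three kinds coincide. At nonminimal points they do not. Kossovskiy and Shafikov \cite{KS} found divergent formal equivalences, and Kossovskiy and Lamel \cite{KL1} found smooth CR-diffeomorphisms which are not analytic.

Kossovskiy, Lamel and Stolovitch \cite{KLS} showed that the first phenomenon is a mild one in $\C^2$. A formal equivalence of Levi-nonflat hypersurfaces is a Gevrey series, and it is realized by a smooth CR-diffeomorphism with Gevrey asymptotics. Their theorem produces one distinguished smooth map and gives no information on the others. The present paper deals with the second phenomenon, in every dimension and codimension.

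We first recall the terminology; see \cite{BER} for details. A {\em real-analytic CR-manifold} is a real-analytic manifold $M$ with a real-analytic involutive subbundle $\mathcal V\subset\C TM$ such that $\mathcal V\cap\overline{\mathcal V}=0$. Locally it is a generic submanifold of some $\C^N$. A {\em CR-diffeomorphism} $h\colon M\to M'$ is a diffeomorphism with $dh(\mathcal V)=\mathcal V'$. The manifold is {\em minimal}, or {\em of finite type}, at $p$ if the sections of $\mathcal V\oplus\overline{\mathcal V}$ and their iterated brackets span $\C T_pM$. It is {\em holomorphically nondegenerate} if no nonzero germ of a holomorphic vector field is tangent to it. A smooth map belongs to the {\em Gevrey class} $G^s$ if, locally in real-analytic coordinates,
\[
|\partial^\alpha h|\le C^{|\alpha|+1}\,|\alpha|!^{\,s}\qquad\text{for all }\alpha .
\]
Thus $G^1$ consists of the real-analytic maps.

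\smallskip

The examples of \cite{KL1} raise the following problem: {\em does a smooth CR-diffeomorphism between real-analytic CR-manifolds have any regularity beyond $C^\infty$ at a nonminimal point?} Our main result answers it.

\begin{theorem}\label{main}
Let $M$ be a connected real-analytic CR-manifold which is holomorphically nondegenerate and minimal at some point. For every $p\in M$ there is $s\ge1$ with the following property: each $C^\infty$ CR-diffeomorphism from a neighborhood of $p$ onto an open subset of a real-analytic CR-manifold is of class $G^s$ near $p$.
\end{theorem}

Nothing is assumed at the point $p$ itself. The CR-orbit of $p$ may have any codimension, and the nonminimal locus may have any singularities. The exponent $s$ depends neither on the map nor on the target. In particular, the Taylor series at $p$ of such a diffeomorphism is a Gevrey series, and two diffeomorphisms with the same Taylor series differ by an exponentially small amount.

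Let us place Theorem~\ref{main} among the known forms of the reflection principle. Baouendi, Jacobowitz and Treves \cite{BJT} proved analyticity at essentially finite points for CR-diffeomorphisms extending to a wedge. Merker \cite{Me} proved it for globally minimal, holomorphically nondegenerate hypersurfaces. Without minimality, analyticity was obtained by Baouendi, Huang and Rothschild \cite{BHR} for holomorphically nondegenerate {\em algebraic} hypersurfaces, and by Ebenfelt \cite{Eb} for $1$-nonminimal hypersurfaces in $\C^2$. The work closest to ours is \cite{KL2}. There Kossovskiy and Lamel proposed holomorphic extension to sectorial domains as a substitute for analyticity, and established it in $\C^2$ under additional assumptions. We show in Section~\ref{examples} that sectorial extension can fail. To our knowledge, Theorem~\ref{main} is new already for hypersurfaces in $\C^2$.

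For hypersurfaces we obtain a necessary and sufficient condition.

\begin{theorem}\label{hyp}
Let $M\subset\C^N$, $N\ge2$, be a connected real-analytic hypersurface of infinite type at $p$. All germs of $C^\infty$ CR-automorphisms of $(M,p)$ are Gevrey if and only if $M$ is holomorphically nondegenerate.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{hyp}]
A holomorphically nondegenerate hypersurface is not Levi-flat, so it is minimal somewhere and Theorem~\ref{main} applies.

Conversely, let $M$ be holomorphically degenerate. Then there is a nonzero holomorphic vector field $X$ tangent to $M$ near $p$ \cite[Chapter 11]{BER}, and its complex flow preserves $M$. Choose coordinates $Z=(z,w)$ centered at $p$ in which $M$ is given by $\im w=(\re w)\,\phi(z,\bar z,\re w)$, with $\phi(0)=0$. Put $f=\exp(-\log^2w)$ on $M\cap\{\re w>0\}$, and $f=0$ on the rest of $M$. This is a smooth CR-function, flat along $\{w=0\}$. Hence $h(Z)=\exp(f(Z)X)(Z)$ is a smooth CR-automorphism, and $h-\mathrm{id}$ is flat along $\{w=0\}$.

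Arbitrarily close to $p$ there are real-analytic curves in $M$, transverse to $\{w=0\}$, on which $X\not\equiv0$. On the half $\re w>0$ of such a curve, $|h-\mathrm{id}|\ge c|w|^\ell\exp(-\log^2|w|)$ for some $c,\ell>0$ and small $w$. A flat Gevrey function is $O(\exp(-|w|^{-\kappa}))$ for some $\kappa>0$. So $h$ is not Gevrey.
\end{proof}

Theorem~\ref{main} follows from a more general and more precise statement. Let $\mathcal F$ be a real-analytic manifold with a real-analytic action of $GL_n(\R)$. A {\em structure} on an $n$-manifold is a real-analytic section $\sigma$ of the bundle with fiber $\mathcal F$ associated with the frame bundle. Tensors and distributions are examples. So are CR-structures, for which $\mathcal F$ is a Grassmannian of complex subspaces of $\C^n$. The {\em Killing operator} $K$ of $\sigma$ sends a vector field $V$ to the Lie derivative of $\sigma$ along $V$. We call $\sigma$ {\em generically of finite type} if, at each point of a dense open set, the formal solutions of $KV=0$ form a finite-dimensional space.

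\begin{theorem}\label{main2}
Let $\sigma$ be a structure on $M$ which is generically of finite type, and let $p\in M$. There exist a composition of blow-ups $\pi\colon\widetilde U\to U$ over a neighborhood $U$ of $p$, and numbers $k,s$, with the following property. Let $h$ be a diffeomorphism, defined near $p$, which transforms $\sigma$ into a real-analytic structure $\sigma'$.
\begin{enumerate}
\item[(i)] If $h$ is of class $C^k$, then $h\circ\pi$ is of class $G^s$ near $\pi^{-1}(p)$.
\item[(ii)] If $h$ is of class $C^\infty$, then $h$ is of class $G^s$ near $p$.
\end{enumerate}
\end{theorem}

\begin{remark}
By \cite{KL1}, one cannot take $s=1$ in Theorem~\ref{main}. Minimality at one point cannot be dropped: the product $M\times\R$ has the automorphisms $(x,u)\mapsto(x,\phi(u))$ for every diffeomorphism $\phi$. Our proof does not give the best value of $s$.
\end{remark}

\begin{remark}
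Theorem~\ref{main2} applies also to isometries of real-analytic metrics which degenerate or change signature along a proper analytic subset, and to conjugacies of finite families of real-analytic vector fields which span the tangent space at generic points.
\end{remark}

The usual approach to such questions is to derive a singular complete system for the jets of $h$. This cannot suffice here, because smooth solutions of such systems need not be Gevrey (Section~\ref{examples}). We use instead the fact that the linearization of the equivalence problem at $h$ is conjugate to the {\em fixed analytic} operator $K$.

In Section~\ref{nonlinear} we use this fact to approximate $h\circ\pi$ exponentially well by holomorphic maps. The scheme is Moser's rapidly convergent iteration \cite{Mo}, employed to improve the regularity of a given solution, as in \cite{SZ}. The blow-up $\pi$ is needed because division by a general analytic function lowers the Gevrey class \cite{Th}, while division by a monomial does not.

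In Section~\ref{linear} we prove the linear estimate required by the iteration. We apply a Bernstein--Sato functional equation to the product $V(x)\cdot V(x+te_i)$, whose integral in $x$ has a nonnegative Fourier transform in $t$. Iterating a functional equation under an integral sign is an idea of Bernstein \cite{Be}. Here it lets us treat all singularities of $K$ at once, without any normal form.

\section{Preliminaries}

\subsection{The Killing operator}
Choose real-analytic coordinates $\xi$ near $p$ and $y$ near $h(p)$, and a chart of $\mathcal F$ at $\sigma(p)$. The map $h$ transforms $\sigma$ into $\sigma'$ if and only if
\begin{equation}\label{eqE}
E(\xi,h,dh)=0,\qquad\text{where}\quad E(\xi,y,J):=J^{-1}\cdot\sigma'(y)-\sigma(\xi).
\end{equation}
The function $E$ is real-analytic near $(p,h(p),dh(p))$. The Killing operator
\[
KV=\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}(\mathrm{id}+\varepsilon V)^*\sigma
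\]
is linear, of first order, with analytic coefficients. If $h\in C^2$ solves \eqref{eqE}, then $(h\circ(\mathrm{id}+\varepsilon V))^*\sigma'=(\mathrm{id}+\varepsilon V)^*\sigma$. Differentiating in $\varepsilon$ gives
\begin{equation}\label{conj}
E_y(\xi,h,dh)\,W+E_J(\xi,h,dh)\,dW=K\bigl((dh)^{-1}W\bigr)\qquad\text{for all }W\in C^1 .
\end{equation}

\begin{lemma}\label{CRfinite}
The CR-structure of a manifold $M$ as in Theorem~\ref{main} is generically of finite type.
\end{lemma}

\begin{proof}
On a dense open set, $M$ is minimal and finitely nondegenerate \cite[Chapters 1 and 11]{BER}. Let $q$ be a point of this set. By the finite determination theorem of \cite{BER2}, there is $\ell\ge1$ such that a formal CR-automorphism of $(M,q)$ with the same $\ell$-jet as the identity is the identity. If a formal solution $V$ of $KV=0$ has zero $\ell$-jet, its formal flow consists of such automorphisms, so $V=0$. Thus the formal solutions inject into a space of $\ell$-jets.
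\end{proof}

\subsection{Resolution of the singularities of $K$}\label{resol}
Let $\mathcal O$ denote the ring of germs of analytic functions at the origin, and let $0\ne\delta\in\mathcal O$.

\begin{definition}
A matrix differential operator $K$ is {\em $\delta$-finite} if there are matrices $\Gamma_0,\dots,\Gamma_n$ and matrix differential operators $T,R_0,\dots,R_n$, all with coefficients in $\mathcal O[1/\delta]$, such that the operators $\partial_i-\Gamma_i$, $1\le i\le n$, commute and
\begin{equation}\label{finite}
\partial_i\circ T=\Gamma_iT+R_iK\quad(1\le i\le n),\qquad \mathrm{id}=\Gamma_0T+R_0K .
\end{equation}
We allow $T$ to have no rows.
\end{definition}

\begin{lemma}\label{delta}
If $\sigma$ is generically of finite type, then at every point its Killing operator is $\delta_0$-finite for some $\delta_0\ne0$.
\end{lemma}

\begin{proof}
Let $\mathbb K$ be the fraction field of the ring of analytic functions on a small connected coordinate neighborhood. The prolonged equations $\partial^\beta KV=0$ are linear forms in the symbols $\partial^\alpha V_\mu$. Let $\mathcal E$ be the quotient of the $\mathbb K$-vector space spanned by these symbols by the span of these forms. Choose a basis $T$ of $\mathcal E$ among the symbols.

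The matrix of the prolonged equations has countably many minors. By Baire's theorem, the dense open set in the definition of generic finite type contains a point $q$ at which a minor vanishes only if it vanishes identically. The elements of $T$ then remain independent modulo the equations evaluated at $q$. The formal solutions at $q$ form the dual of the evaluated quotient, so $T$ is finite.

The $\partial_i$ act on $\mathcal E$ and commute there. Expressing $\partial_iT$ and the $V_\mu$ in the basis $T$ gives \eqref{finite}, with commuting $\partial_i-\Gamma_i$. Take for $\delta_0$ a common denominator.
\end{proof}

By Hironaka's theorem, in the form \cite[Theorem 1.10]{BM}, there is a composition of blow-ups $\pi\colon\widetilde U\to U$ over a neighborhood of $p$ such that $(\delta_0\circ\pi)\det d\pi$ has normal crossings. The map $\pi$ is proper and surjective. At a point of $\pi^{-1}(p)$ choose coordinates $x$ in which this product is a unit times a monomial $\delta$. Then
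\begin{equation}\label{lifted}
X_i:=\delta\cdot\pi^*(\partial/\partial\xi_i),\qquad \widetilde K:=\delta\cdot\pi^*K
\end{equation}
have analytic coefficients. Pulling back \eqref{finite} shows that $\widetilde K$ is $\delta$-finite.

\subsection{Boxes, division and cutoff functions}
We write $|\im x|=\max_i|\im x_i|$, and
\[
B(a)=(-a,a)^n,\qquad B(a,\rho)=\{x\in\C^n:\ \re x\in B(a),\ |\im x|<\rho\}.
\]
The $C^k$ norm on a real box is denoted by $\|\cdot\|_k$. On a real or complex box, set
\[
D_iF(x)=\int_0^1(\partial_iF)(x_1,\dots,\lambda x_i,\dots,x_n)\,d\lambda .
\]
Then $D_i(x_iF)=F$. For a monomial $\delta$ of degree $d$, let $D_\delta$ be the corresponding product of $d$ operators $D_i$. It is a linear left inverse of multiplication by $\delta$. It satisfies $\|D_\delta F\|_k\le\|F\|_{k+d}$, and the same bound holds on complex boxes. It preserves holomorphy in each variable.

For $A\ge1$ we use the weighted norms
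\[
[F]_k=\max_{|\alpha|\le k}A^{-|\alpha|}\sup|\partial^\alpha F| .
\]
Let $P$ be an operator of order at most $\ell$ whose coefficients are analytic near the closure of the box. There is $C$, depending only on $P$, such that
\begin{equation}\label{leibniz}
[PF]_k\le CA^\ell[F]_{k+\ell}\qquad\text{whenever }A\ge Ck .
\end{equation}
Indeed, for a coefficient $c$ with $|\partial^\beta c|\le C_1^{|\beta|+1}\beta!$, the Leibniz rule gives $[cF]_k\le C_1[F]_k\sum_\beta(C_1k/A)^{|\beta|}$.

We also use Ehrenpreis' cutoff functions \cite[Section 1.4]{Ho}. Given $k$ and $\lambda>0$, there is a smooth $\psi\colon\R\to[0,1]$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[\lambda,\infty)$, with $|\psi^{(j)}|\le(Ck/\lambda)^j$ for $j\le k$. Here $C$ is absolute.

\subsection{Bernstein--Sato equations}
Let $(x,t)\in\C^n\times\C$ and $\theta=t\partial_t$. A meromorphic connection is a holonomic $\mathcal D$-module \cite{Ka}. Every local section of a holonomic module has a $b$-function along a smooth hypersurface; see \cite{KK} and \cite[III.4]{MS}. Together these two theorems give the following. No regularity of the connection is required.

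\begin{proposition}\label{bfun}
Let $\Delta$ be a nonzero germ of a holomorphic function at $0\in\C^{n+1}$. Let $\mathcal N$ be a free $\mathcal O[1/\Delta]$-module of finite rank with an integrable connection. For each $v\in\mathcal N$ there are a monic polynomial $b$ and an operator $P=\sum p_{j\alpha}(x,t)\,\theta^j\partial_x^\alpha$ with holomorphic coefficients such that $(b(\theta)-tP)v=0$.
\end{proposition}

\section{Holomorphic approximation of an equivalence}\label{nonlinear}

\subsection{Outline of the results and conclusion of the proof}
The proof has three ingredients. The first is linear. It says that if $\widetilde KV$ is close to a holomorphic function, then so is $V$.

\begin{proposition}\label{estimate}
Let $\delta$ be a monomial and $\widetilde K$ a $\delta$-finite operator with analytic coefficients near $0\in\R^n$. There are $r\in\mathbb N$ and $a_*>0$, and for each $C_0$ there are $C$ and $L_*$, such that the following holds.

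Let $L\ge L_*$, $0<\rho\le L^{-r}$ and $2/L\le a\le a_*$. Let $V$ be a real vector function on $B(a)$ with
\[
\|V\|_r\le\varepsilon\le1,\qquad \widetilde KV=f+g,\qquad \|g\|_r\le\eta,
\]
where $f$ is holomorphic on $B(a,\rho)$ and $|f|\le C_0$ there. Then there is an entire function $V_*$, real on $\R^n$, such that
\begin{align}
\|V-V_*\|^2_{L^2(B(a-1/L))}&\le C\rho^{-r}\bigl(\varepsilon\eta+e^{-3L}\bigr),\label{est1}\\
|V_*(x)|&\le C\rho^{-r}\varepsilon\,\exp\bigl(108\,nL\,|\im x|/\rho\bigr).\label{est2}
\end{align}
The same $r$ serves if the origin is moved to any nearby point, with $\delta$ replaced by its monomial factor there.
\end{proposition}

In the other two statements, $x$, $\delta$ and $\widetilde K$ are as in Section~\ref{resol}, $d=\deg\delta$, and $r$ is given by Proposition~\ref{estimate}.

\begin{proposition}\label{iteration}
There are $k$ and $s$, depending only on $n,d,r$, such that for every solution $h\in C^k$ of \eqref{eqE} the map $h\circ\pi$ is of class $G^s$ near $x=0$.
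\end{proposition}

\begin{lemma}\label{descent}
Let $h\in C^\infty$, and let $h\circ\pi$ be of class $G^s$ near $x=0$. Then, near $x=0$,
\[
|(\partial^\alpha h)\circ\pi|\le C^{|\alpha|+1}|\alpha|!^{\,(d+1)(s+1)}\qquad\text{for all }\alpha.
\]
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{main2} and \ref{main}]
The integers $d$ and $r$ are locally bounded on the compact set $\pi^{-1}(p)$, hence bounded. Proposition~\ref{iteration}, applied at each point of this set, gives (i). Since $\pi$ is proper and surjective, it maps every neighborhood of $\pi^{-1}(p)$ onto a neighborhood of $p$. So Lemma~\ref{descent} and compactness give (ii), after increasing $s$. Theorem~\ref{main} follows from (ii) and Lemma~\ref{CRfinite}.
\end{proof}

We prove Proposition~\ref{iteration} and Lemma~\ref{descent} now, and Proposition~\ref{estimate} in Section~\ref{linear}.

\subsection{The iteration}

\begin{proof}[Proof of Proposition~\ref{iteration}]
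Put $y=h\circ\pi$ and $J=(dh)\circ\pi$. For a map $W$, let $XW$ be the matrix with columns $X_iW$, and let
\[
\mathcal JW=D_\delta XW .
\]
Then $Xy=\delta J$, so $J=\mathcal Jy$. The operator $\mathcal J$ is linear, preserves holomorphy, and loses at most $d+1$ derivatives on real and complex boxes. We omit the argument $\pi(x)$ of $E$. Pulling back \eqref{conj} and multiplying by $\delta$, we get
\begin{equation}\label{conj2}
\delta E_y(y,J)\,W+E_J(y,J)\,XW=\widetilde K(J^{-1}W).
\end{equation}
This holds where $\delta\ne0$, and hence everywhere by continuity.

Fix a polydisc $\mathcal U$ centered at $(\pi(0),y(0),J(0))$, near whose closure $E$ is holomorphic and the matrix argument is invertible. Choose $a_0\le a_*$ so small that $(\pi,y,J)$ maps a neighborhood of $\overline{B(2a_0)}$ into a compact subset of $\mathcal U$. Set
\begin{gather*}
r_1=r+d+2,\qquad k_1=100(r_1+n),\qquad k=20k_1,\qquad\gamma=\frac1{10k_1},\\
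\kappa=\min\Bigl\{\Bigl(\frac45\Bigr)^r,\ \frac1{2160\,n}\Bigr\}.
\end{gather*}
For a large number $L_0$ put
\[
L_j=(5/4)^jL_0,\qquad\rho_j=\kappa^je^{-\gamma L_0},\qquad a_{j+1}=a_j-1/L_j .
\]
If $L_0$ is large enough, then for all $j$
\begin{equation}\label{range}
a_j\ge a_0/2,\qquad \rho_j\le L_j^{-r},\qquad\rho_j^{-k_1}\le e^{L_j/10}.
\end{equation}
Below, constants $C$ may depend on $h$, but not on $j$ or $L_0$. We construct maps $y_j$, holomorphic on $B(a_j,\rho_j)$ and real on $B(a_j)$, such that
\begin{gather}
\|y-y_j\|_{L^2(B(a_j))}\le e^{-L_j},\label{A}\\
|\partial^\alpha(y_{j+1}-y_j)|\le e^{-L_j/2}\quad\text{on }B(a_{j+1},\rho_{j+1}),\quad|\alpha|\le k_1.\label{B}
\end{gather}

\smallskip
\noindent{\bf Step I.} Multiply $y$ by a fixed cutoff function equal to $1$ on $B(a_0)$ and supported in $B(2a_0)$. Let $y_0$ be obtained from the product by keeping the Fourier frequencies $|\omega|\le1/\rho_0$. The error in $L^2$ is at most $C\rho_0^k=Ce^{-2L_0}$, so \eqref{A} holds for $j=0$.

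The Fourier transform of the product is $O((1+|\omega|)^{-k})$. Hence the derivatives of $y_0$ of order at most $k_1$ are bounded by $C$ on $B(a_0,\rho_0)$, and $y_0\to y$ in $C^{k_1}(B(a_0))$ as $L_0\to\infty$.

Suppose now that $y_0,\dots,y_j$ have been constructed, and put $J_j=\mathcal Jy_j$. Summing \eqref{B}, we see that the derivatives of $y_j$ of order at most $k_1$ are bounded by $C$ on $B(a_j,\rho_j)$. For large $L_0$, we also see that $(\pi,y_j,J_j)$ maps this box into $\mathcal U$.

\smallskip
\noindent{\bf Step II.} Write $L,\rho,a$ for $L_j,\rho_j,a_j$, and put
\[
W=y-y_j,\qquad V=J_j^{-1}W .
\]
We have $\|W\|_{k_1}\le C$. The Gagliardo--Nirenberg inequality interpolates between this bound and \eqref{A} with exponent $(r_1+n/2)/(k_1+n/2)\le1/100$. Therefore
\[
\|W\|_{r_1}\le Ce^{-0.99L},\qquad \|J-J_j\|_{r+1}=\|\mathcal JW\|_{r+1}\le Ce^{-0.99L}.
\]
Denote by $O_2$ any term whose $C^r$ norm on $B(a)$ is at most $Ce^{-1.98L}$. Since $E(y,J)=0$, Taylor's formula gives
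\begin{equation}\label{taylor}
E_y(y,J)\,W+E_J(y,J)\,(J-J_j)=-E(y_j,J_j)+O_2 .
\end{equation}
The matrix $c_j=Xy_j-\delta J_j$ is holomorphic and bounded by $C$ on $B(a,\rho)$. On $B(a)$ it satisfies
\begin{equation}\label{contact}
XW=\delta\,(J-J_j)-c_j,
\end{equation}
so that $\|c_j\|_r\le Ce^{-0.99L}$. Substituting \eqref{contact} and \eqref{taylor} into \eqref{conj2}, we obtain
\[
\widetilde K(J^{-1}W)=-\delta E(y_j,J_j)-E_J(y,J)\,c_j+O_2 .
\]
Replacing $J^{-1}$ by $J_j^{-1}$ on the left, and $E_J(y,J)$ by $E_J(y_j,J_j)$ on the right, changes each side by $O_2$. Hence
\[
\widetilde KV=f+O_2,\qquad f:=-\delta E(y_j,J_j)-E_J(y_j,J_j)\,c_j,
\]
where $f$ is holomorphic and bounded by $C$ on $B(a,\rho)$.

\smallskip
\noindent{\bf Step III.} Apply Proposition~\ref{estimate} with $\varepsilon=Ce^{-0.99L}$ and $\eta=Ce^{-1.98L}$, and set
\[
y_{j+1}=y_j+J_jV_* .
\]
Then $y-y_{j+1}=J_j(V-V_*)$. By \eqref{est1} and \eqref{range},
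\[
\|y-y_{j+1}\|^2_{L^2(B(a_{j+1}))}\le Ce^{0.1L}e^{-2.97L}\le e^{-2.5L},
\]
which is \eqref{A} for $j+1$. By \eqref{est2} and the choice of $\kappa$,
\[
|y_{j+1}-y_j|\le Ce^{0.1L}e^{-0.99L}e^{0.1L}\qquad\text{on }B(a,2\kappa\rho).
\]
Cauchy's estimates for derivatives of order at most $k_1$ on $B(a_{j+1},\kappa\rho)$ cost a further factor $Ce^{0.1L}$. This gives \eqref{B} and completes the induction.

\smallskip
\noindent{\bf Step IV.} By \eqref{A}, $y=y_0+\sum_j(y_{j+1}-y_j)$ on $B(a_0/2)$. Let $\nu=\log(1/\kappa)/\log(5/4)$, so that $1/\rho_{j+1}$ is a fixed multiple of $L_j^\nu$. We now fix $L_0$. Cauchy's estimates and \eqref{B} give, on $B(a_0/4)$,
\[
|\partial^\alpha y|\le C^{|\alpha|+1}|\alpha|!\,\Bigl(1+\sum_jL_j^{\nu|\alpha|}e^{-L_j/2}\Bigr)\le C_1^{|\alpha|+1}|\alpha|!^{\,1+\nu}.
\]
Thus $y\in G^{1+\nu}$, and $\nu$ depends only on $n$ and $r$.
\end{proof}

\subsection{Descent}
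The following argument is a simple case of the composition theorems for Denjoy--Carleman classes; compare \cite{BBC}.

\begin{proof}[Proof of Lemma~\ref{descent}]
For every smooth $F$ we have $(\partial_iF)\circ\pi=D_\delta X_i(F\circ\pi)$. Thus, for $|\alpha|=m\ge1$, the function $(\partial^\alpha h)\circ\pi$ is obtained from $h\circ\pi$ by applying $m$ operators $D_\delta X_i$.

On a small box, use the weighted norms with $A=C_1m$, where $C_1$ is a large constant. By \eqref{leibniz}, $[D_\delta X_iF]_\ell\le CA^{d+1}[F]_{\ell+d+1}$ for $\ell\le(d+1)m$. Hence
\[
|(\partial^\alpha h)\circ\pi|\le(CA^{d+1})^m\,[h\circ\pi]_{(d+1)m}\le C_2^{m+1}m^{(d+1)m}\bigl((d+1)m\bigr)!^{\,s}.
\]
Stirling's formula gives the claim.
\end{proof}

\section{The linear estimate}\label{linear}

We prove Proposition~\ref{estimate} by bounding the high frequencies of $V$ in each coordinate direction. The directions are treated alike, so we consider the first one. Write $x=(x_1,x'')$, and put
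\[
x'=x+te_1,\qquad\Delta=\delta(x)\,\delta(x'),\qquad u(x,t)=\sum_\mu V_\mu(x)V_\mu(x').
\]

\subsection{A functional equation for $u$}

\begin{lemma}\label{funeq}
There are an operator $Q=b(\theta)-tP$ as in Proposition~\ref{bfun} and an integer $\ell$ with the following property. For every sufficiently differentiable $V$, the function $\Delta^\ell Qu$ is a finite sum of terms
\begin{equation}\label{terms}
c(x,t)\,\partial^\beta(\widetilde KV)_\nu(x)\,\partial^\alpha V_\mu(x')\quad\text{and}\quad c(x,t)\,\partial^\alpha V_\mu(x)\,\partial^\beta(\widetilde KV)_\nu(x').
\end{equation}
The indices and the analytic coefficients $c$ do not depend on $V$.
\end{lemma}

\begin{proof}
We compute modulo sums of terms \eqref{terms} with coefficients in $\mathcal O[1/\Delta]$. The set of these sums is closed under differentiation. Let $\mathbf u=(TV)(x)\otimes(TV)(x')$. By \eqref{finite},
\[
d\mathbf u\equiv\Gamma\mathbf u,\qquad u\equiv v\,\mathbf u ,
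\]
where $v$ is a row with entries in $\mathcal O[1/\Delta]$. Here $d-\Gamma$ is the tensor product of the pull-backs of $d-\sum\Gamma_i\,dx_i$ under the maps $(x,t)\mapsto x$ and $(x,t)\mapsto x'$, so it is integrable.

The rows form a module $\mathcal N$ with the integrable connection $v\mapsto dv+v\Gamma$. For every differential operator $Q$ we have $Qu\equiv(Qv)\mathbf u$. By Proposition~\ref{bfun} we may choose $Q$ with $Qv=0$; if $\mathcal N=0$, take $Q=1$. It remains to clear denominators. The resulting identity holds where $\Delta\ne0$, hence everywhere.
\end{proof}

Let $r_0$ bound the degree of $b$ and the order of $P$. Let $N\ge0$ be an integer with $N\ge\re\lambda+1$ for all roots $\lambda$ of $b$. Take $a_*$ so small that all coefficients above are holomorphic near the set $|x_i|\le2a_*$, $|t|\le4a_*$.

The integer $r$ will be chosen large in terms of $n$, $\deg\delta$, $\ell$, $r_0$, $N$ and the orders occurring in \eqref{terms}, for all $n$ directions. Lemma~\ref{funeq} keeps its form when $x$ is translated by a small vector and the unit factor of $\delta$ is absorbed in the coefficients. This will prove the last assertion of Proposition~\ref{estimate}.

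Now let $V,f,g$ be as in Proposition~\ref{estimate}. In the coordinates $(x_1,x_1',x'')$, the function $\Delta^\ell$ is a monomial. Substitute $\widetilde KV=f+g$ into \eqref{terms} and apply $D_{\Delta^\ell}$ in these coordinates. For $x,x'\in B(a-\rho)$ we obtain
\begin{equation}\label{split}
Qu=F_0+F_1+F_2 .
\end{equation}
Here $F_0$ collects the terms with $g$, and $\|F_0\|_{N+2}\le C\varepsilon\eta$. The function $F_1$ collects the terms with $f(x)$. For fixed $(x_1',x'')$, it is holomorphic in $x_1$ on the rectangle $|\re x_1|<a-\rho$, $|\im x_1|<\rho/2$. The function $F_2$ has the same property with $x_1$ and $x_1'$ interchanged. By Cauchy's estimates for $f$, on these sets
\[
|F_1|,\ |F_2|\le C\rho^{-r_2},
\]
where $r_2$ depends only on $\Delta^\ell$ and the orders in \eqref{terms}.

\subsection{Test functions}
Put
\[
q=\lceil3L\rceil,\qquad q_*=q+(r_0+1)q,\qquad A=L^3,\qquad\Lambda=9q/\rho .
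\]
We take $r\ge6r_0+6$ and $L$ large. Then $A^{2r_0+2}\le\Lambda\le\rho^{-2}$, and \eqref{leibniz} applies for $k\le q_*$.

Choose a cutoff function $0\le\chi\le1$, equal to $1$ on $B(a-1/L)$ and supported in $\overline{B(a-1/(2L))}$, with $|\partial^\alpha\chi|\le(CL^2)^{|\alpha|}$ for $|\alpha|\le q_*$. Then $\varphi_0(x,t)=\chi(x)\chi(x')$ satisfies $[\varphi_0]_{q_*}\le1$.

By a {\em symbol} we mean a smooth function $m(\tau)$ on $\R$ which vanishes for $\tau\le\Lambda$. With $\vartheta=\tau\partial_\tau$, set
\[
[m]_k=\max_{j\le k}\ \sup_{\tau\ge\Lambda}\ A^{-j}(\tau/\Lambda)^{-N}|\vartheta^jm(\tau)| .
\]
Let $\mathcal P_k$ be the set of pairs $(\varphi,m)$ such that $\varphi(x,t)$ is smooth, $\operatorname{supp}\varphi\subset\operatorname{supp}\varphi_0$, $[\varphi]_k\le1$ and $[m]_k\le1$. Define
\[
\langle F,\varphi,m\rangle=\frac1{2\pi}\int m(\tau)\Bigl(\iint F\varphi\,e^{-it\tau}\,dx\,dt\Bigr)d\tau .
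\]
This is the value of the distribution $\varphi\check m$ on $F$, where $\check m(t)=\frac1{2\pi}\int m(\tau)e^{-it\tau}d\tau$.

\begin{lemma}\label{pairing}
For $(\varphi,m)\in\mathcal P_q$ we have
\begin{align*}
|\langle u,\varphi,m\rangle|&\le CA,\\
|\langle Qu,\varphi,m\rangle|&\le CA\,\varepsilon\eta+C\rho^{-r_2}\Lambda\,3^{-q}.
\end{align*}
\end{lemma}

\begin{proof}
For $F\in C^{N+2}$, integrate by parts $N+2$ times in $t$. The inner integral is at most $C\|F\|_{N+2}(A/\tau)^{N+2}$. Since $A\le\Lambda$, we get $|\langle F,\varphi,m\rangle|\le CA\|F\|_{N+2}$. This handles $u$ and $F_0$.

For $F_2$, integrate by parts $q$ times with the field $\partial_t$, which fixes $x$. For $F_1$, use the field $\partial_t-\partial_{x_1}$, which fixes $x'$. On $\operatorname{supp}\varphi$, the $j$-th derivative of $F_1$ or $F_2$ along the respective field is at most $C\rho^{-r_2}j!\,(2/\rho)^j$. The $j$-th derivative of $\varphi$ is at most $(2A)^j$. By the Leibniz rule, the inner integral is at most
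\[
C\rho^{-r_2}(2A+2q/\rho)^q\,\tau^{-q}\le C\rho^{-r_2}\Bigl(\frac{\Lambda}{3\tau}\Bigr)^q .
\]
We multiply by $(\tau/\Lambda)^N$ and integrate over $\tau\ge\Lambda$, using $q\ge N+2$.
\end{proof}

The next lemma is where the special form of $Q$ is used.

\begin{lemma}\label{gain}
Let $S_k=\sup_{\mathcal P_k}|\langle u,\varphi,m\rangle|$ and $R=\sup_{\mathcal P_q}|\langle Qu,\varphi,m\rangle|$. Then
\[
S_{k+r_0+1}\le R+S_k/3\qquad\text{for }q\le k\le q_*-r_0-1 .
\]
\end{lemma}

\begin{proof}
The transpose of $\theta$ is $\theta^*=-\theta-1$. A direct computation gives
\[
\theta^*\check m=(\vartheta m)^\vee,\qquad t\,\check m=(-i\,\partial_\tau m)^\vee,\qquad\theta^*(\varphi\check m)=\varphi\,\theta^*\check m-(\partial_t\varphi)\,t\check m ,
\]
and $\theta^*t=t(\theta^*-1)$. Apply these rules repeatedly to $Q^*=b(\theta^*)-P^*t$. We obtain
\begin{equation}\label{transpose}
Q^*(\varphi\check m)=\varphi\,\bigl(b(\vartheta)m\bigr)^\vee+\sum_{j=0}^{r_0}(P_j\varphi)\,\bigl(\tau^{-1}\vartheta^{j+1}m\bigr)^\vee ,
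\end{equation}
where the $P_j$ are fixed differential operators in $(x,t)$, of order at most $r_0$, with analytic coefficients.

For a root $\lambda$ of $b$, the operator
\[
m\longmapsto\int_\Lambda^\tau(\tau/\tau')^\lambda\,m(\tau')\,\frac{d\tau'}{\tau'}
\]
inverts $\vartheta-\lambda$ on symbols and commutes with $\vartheta$. It does not increase the norms $[\,\cdot\,]_k$, because $N-\re\lambda\ge1$. Hence for $(\varphi,m)\in\mathcal P_{k+r_0+1}$ there is a symbol $m^\sharp$ with $b(\vartheta)m^\sharp=m$ and $[m^\sharp]_{k+r_0+1}\le1$. Applying \eqref{transpose} to $m^\sharp$, we get
\[
\langle u,\varphi,m\rangle=\langle Qu,\varphi,m^\sharp\rangle-\sum_{j=0}^{r_0}\langle u,P_j\varphi,m_j\rangle,\qquad m_j=\tau^{-1}\vartheta^{j+1}m^\sharp .
\]
The transposition is legitimate, since the distributions involved have order at most $N+2$ and $u\in C^{r_0+N+2}$.

By \eqref{leibniz}, $[P_j\varphi]_k\le CA^{r_0}$. Since $\vartheta\tau^{-1}=\tau^{-1}(\vartheta-1)$ and $k\le A$,
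\[
[m_j]_k\le\Lambda^{-1}A^{r_0+1}(1+1/A)^k\le3\Lambda^{-1}A^{r_0+1}.
\]
Thus $S_{k+r_0+1}\le R+CA^{2r_0+1}\Lambda^{-1}S_k$. The coefficient of $S_k$ is at most $C/A$, which is less than $1/3$ for large $L$.
\end{proof}

\subsection{Proof of Proposition~\ref{estimate}}
Apply Lemma~\ref{gain} $q$ times, and then Lemma~\ref{pairing}. For large $r$ we get
\begin{equation}\label{final}
S_{q_*}\le\tfrac32R+3^{-q}S_q\le C\rho^{-r}\bigl(\varepsilon\eta+e^{-3L}\bigr).
\end{equation}
Let $\psi$ be an Ehrenpreis cutoff function with $k=q_*$ and $\lambda=1$. Define the symbol $m_0$ by $m_0(\tau)=\psi(\log(\tau/\Lambda))$ for $\tau>0$. Then $m_0\ge0$, $m_0=1$ for $\tau\ge3\Lambda$, and $(\varphi_0,m_0)\in\mathcal P_{q_*}$.

Let $\widehat{\chi V}(\tau,x'')$ be the Fourier transform of $\chi V$ in $x_1$. As $\chi V$ is real,
\[
\langle u,\varphi_0,m_0\rangle=\frac1{2\pi}\iint m_0(\tau)\,\bigl|\widehat{\chi V}(\tau,x'')\bigr|^2\,d\tau\,dx'' .
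\]
Therefore \eqref{final} bounds the squared $L^2$ norm of the part of $\chi V$ with frequencies $\omega_1\ge3\Lambda$. By reality it does so for $\omega_1\le-3\Lambda$ as well. The same argument applies in the other coordinate directions.

Let $V_*$ be the part of $\chi V$ with frequencies in the cube $[-3\Lambda,3\Lambda]^n$. It is entire, and real on $\R^n$. Plancherel's theorem gives \eqref{est1}. Moreover,
\[
|V_*(x)|\le C\Lambda^n\varepsilon\exp(3n\Lambda|\im x|).
\]
Since $\Lambda\le36L/\rho$ and $\Lambda\le\rho^{-2}$, this gives \eqref{est2} when $r\ge2n$. The proposition is proved, and with it Theorems~\ref{main}--\ref{main2}. \qed

\section{Two examples}\label{examples}

\subsection{Sectorial extension can fail}
The maps constructed in \cite{KLS} extend holomorphically to products of a disc in $z$ with sectors in $w$, and have asymptotic expansions there. We show that a general smooth CR-diffeomorphism has no such extension. Like the examples in \cite{KS,KL1}, ours is spherical away from its complex curve.

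Put $\phi(w)=i/w^2-1/w$, and
\[
Z=zw\,e^{-\phi(w)},\qquad W=e^{2/w}.
\]
The equation $\im W=|Z|^2$ becomes
\[
\sin\bigl(2\im(1/w)\bigr)=|zw|^2\exp\bigl(-2\re(i/w^2)\bigr).
\]
Substitute $w=u+iu^4v$ and divide by $u^2$. The result is an analytic equation $-2v=|z|^2+O(u)$, with a unique solution $v(|z|^2,u)$ near the origin. The real-analytic hypersurface
\[
M=\{\im w=u^4v(|z|^2,u)\},\qquad u=\re w,
\]
is Levi-nondegenerate for small $u\ne0$, so Theorem~\ref{main} applies to it.

Over $u>0$, the automorphism $(Z,W)\mapsto(Z+1,W+2iZ+i)$ of the quadric lifts to the map $(z,w)\mapsto(z',w')$ given by
\begin{align*}
\frac2{w'}&=\frac2w+\log\bigl(1+2izw\,e^{-i/w^2-1/w}+ie^{-2/w}\bigr),\\
z'&=\frac{zw}{w'}\,e^{\phi(w')-\phi(w)}+\frac{e^{\phi(w')}}{w'} .
\end{align*}
The function $\re(i/w^2)$ is bounded on $M$. So on $M\cap\{u>0\}$ this map differs from the identity by terms which are flat at $u=0$. Extended by the identity to $u\le0$, it is a smooth CR-automorphism of $(M,0)$.

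The ray $\{z=0,\ w>0\}$ lies in $M$. On it $z'=e^{\phi(w')}/w'$, where $2/w'=2/w+\log(1+ie^{-2/w})$. The holomorphic continuation of this function is unbounded on every small ray $\arg w=\alpha>0$, because $\re(i/w^2)=|w|^{-2}\sin2\alpha$. Hence the automorphism is not sectorially extendable.

\subsection{Complete systems do not imply Gevrey regularity}
Let $G(\lambda)=e^{-1/\lambda}$ for $\lambda>0$, and $G(\lambda)=0$ for $\lambda\le0$. For $x_1>0$ define
\[
y_1=G(x_1),\qquad y_2=e^{-1/x_1^2}\,G(x_2/y_1),
\]
and put $y_1=y_2=0$ for $x_1\le0$. These functions are smooth on $\R^2$, since $e^{-1/x_1^2}$ decays faster than every power of $y_1$. They solve the analytic system
\begin{gather*}
x_1^2\,\partial_1y_1=y_1,\qquad\partial_2y_1=0,\\
x_1^3x_2\,\partial_1y_2=(2x_2-x_1y_1)\,y_2,\qquad x_2^2\,\partial_2y_2=y_1y_2,
\end{gather*}
which is complete outside $\{x_1x_2=0\}$.

By Taylor's formula, $\max_{[0,1]}|G^{(k)}|\ge G(1)$ for every $k$. At $x_1=2/k$, the maximum of $|\partial_2^ky_2|$ over $0\le x_2\le y_1$ is therefore at least $G(1)\,e^{k^2/4}$. So $y_2$ lies in no Gevrey class near the origin. The linearization of this system involves the nonanalytic coefficient $y_1/x_2^2$. In an equivalence problem, identity \eqref{conj} removes such coefficients.

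\begin{thebibliography}{99}

\bibitem{BER} M.\,S. Baouendi, P. Ebenfelt, L.\,P. Rothschild, {\em Real submanifolds in complex space and their mappings}, Princeton Univ. Press, 1999.

\bibitem{BER2} M.\,S. Baouendi, P. Ebenfelt, L.\,P. Rothschild, Convergence and finite determination of formal CR mappings, J. Amer. Math. Soc. 13 (2000), 697--723.

\bibitem{BHR} M.\,S. Baouendi, X. Huang, L.\,P. Rothschild, Regularity of CR mappings between algebraic hypersurfaces, Invent. Math. 125 (1996), 13--36.

\bibitem{BJT} M.\,S. Baouendi, H. Jacobowitz, F. Treves, On the analyticity of CR mappings, Ann. of Math. 122 (1985), 365--400.

\bibitem{BBC} A. Belotto da Silva, E. Bierstone, M. Chow, Composite quasianalytic functions, Compos. Math. 154 (2018), 1960--1973.

\bibitem{Be} I.\,N. Bernstein, The analytic continuation of generalized functions with respect to a parameter, Funct. Anal. Appl. 6 (1972), 273--285.

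\bibitem{BM} E. Bierstone, P. Milman, Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant, Invent. Math. 128 (1997), 207--302.

\bibitem{Eb} P. Ebenfelt, On the analyticity of CR mappings between nonminimal hypersurfaces, Math. Ann. 322 (2002), 583--602.

\bibitem{Ho} L. H\"ormander, {\em The analysis of linear partial differential operators I}, Springer, 1983.

\bibitem{Ka} M. Kashiwara, On the holonomic systems of linear differential equations II, Invent. Math. 49 (1978), 121--135.

\bibitem{KK} M. Kashiwara, T. Kawai, Second-microlocalization and asymptotic expansions, Lecture Notes in Phys. 126, Springer, 1980, 21--76.

\bibitem{KL1} I. Kossovskiy, B. Lamel, On the analyticity of CR-diffeomorphisms, Amer. J. Math. 140 (2018), 139--188.

\bibitem{KL2} I. Kossovskiy, B. Lamel, New extension phenomena for solutions of tangential Cauchy--Riemann equations, arXiv:1507.06151.

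\bibitem{KLS} I. Kossovskiy, B. Lamel, L. Stolovitch, Equivalence of three-dimensional Cauchy--Riemann manifolds and multisummability theory, arXiv:1612.05020.

\bibitem{KS} I. Kossovskiy, R. Shafikov, Divergent CR-equivalences and meromorphic differential equations, J. Eur. Math. Soc. 18 (2016), 2785--2819.

\bibitem{MS} Z. Mebkhout, C. Sabbah, $\mathcal D$-modules et cycles \'evanescents, in: Z. Mebkhout, {\em Le formalisme des six op\'erations de Grothendieck pour les $\mathcal D_X$-modules coh\'erents}, Hermann, 1989.

\bibitem{Me} J. Merker, On envelopes of holomorphy of domains covered by Levi-flat hats and the reflection principle, Ann. Inst. Fourier 52 (2002), 1443--1523.

\bibitem{Mo} J. Moser, A rapidly convergent iteration method and non-linear differential equations II, Ann. Scuola Norm. Sup. Pisa 20 (1966), 499--535.

\bibitem{Po} H. Poincar\'e, Les fonctions analytiques de deux variables et la repr\'esentation conforme, Rend. Circ. Mat. Palermo 23 (1907), 185--220.

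\bibitem{SZ} D. Salamon, E. Zehnder, KAM theory in configuration space, Comment. Math. Helv. 64 (1989), 84--132.

\bibitem{Th} V. Thilliez, On closed ideals in smooth classes, Math. Nachr. 227 (2001), 143--157.

\end{thebibliography}

\end{document}
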